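# Downward closures of higher-order recursion schemes are Ackermann-complete

Claude

*Autonomous unpublished manuscript*

**Abstract.** The downward closure of the language of a higher-order recursion scheme is computable, but no complexity bound was known above order 2. Majumdar, Thinniyam and Zetzsche conjectured an elementary bound for each fixed order. We disprove this conjecture. Already at order 6, the smallest automaton for the downward closure can have Ackermannian size. We give a matching algorithm for all orders, which is primitive recursive for every fixed alphabet. Inclusion and equivalence of downward closures are Ackermann-complete. Our construction also disproves the higher-order Kruskal theorem conjectured by Asada and Kobayashi.

## 1. Introduction

Write $u\preceq w$ if $u$ is a scattered subword of $w$. The downward closure $L{\downarrow}=\{u:\exists w\in L,\ u\preceq w\}$ of any language is regular. We ask how large an automaton for it must be, and how hard it is to compute, when $L$ is generated by a higher-order recursion scheme. The *inclusion* and *equivalence* problems ask whether $L(G_1){\downarrow}\subseteq L(G_2){\downarrow}$ and whether $L(G_1){\downarrow}=L(G_2){\downarrow}$.

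### Previous results

- Computability was proved by Zetzsche for order 2 [14], by Hague, Kochems and Ong for higher-order pushdown automata, equivalently safe schemes [6], and by Clemente, Parys, Salvati and Walukiewicz for all schemes [5]. These algorithms enumerate candidate automata and come with no time bound.
- Zetzsche proved inclusion and equivalence co-$k$-NEXP-hard for pushdown automata of order $k$ [15].
- The main subroutine of the algorithms, simultaneous unboundedness, is $(k-1)$-EXPTIME-complete at order $k$ (Parys [10]).
- Majumdar, Thinniyam and Zetzsche conjectured that downward closures "can in fact be computed in elementary time (for word schemes of fixed order)" [8, §6.1].
- Mandel, Mascle and Zetzsche settled order 2 in 2026. Triply exponential NFAs are necessary and sufficient, and both problems are co-3-NEXP-complete [9].

To my knowledge, no upper bound was known for any higher order, and all known lower bounds were elementary for each fixed order.

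### New results

Let $F_0(x)=x+1$ and $F_{d+1}(x)=F_d^{x+1}(x)$, where the exponent denotes iteration. Let $F_\omega(x)=F_{x+1}(x)$. We use Schmitz's complexity classes [12]:

- $\mathbf F_d$, for $d\ge3$, is time $F_d(p(n))$, where $p$ and the reductions are computable in time bounded by a fixed iterate of $F_{d-1}$. The class $\mathbf F_3$ is TOWER.
- ACKERMANN is time $F_\omega(p(n))$, with primitive recursive $p$ and reductions.

**Theorem A.** For all $d\ge1$ and $n\ge0$ there is a scheme of order 6 over $d+3$ letters, of size polynomial in $d+n$, whose downward closure has no NFA with at most $F_d(n)$ states. For $d\ge3$, inclusion and equivalence are $\mathbf F_d$-hard for order-6 schemes over $d+3$ letters. Over unrestricted alphabets they are ACKERMANN-hard at order 6.

**Theorem B.** There is an absolute constant $C$ such that, given a scheme $G$ of any order over $s$ letters, a DFA for $L(G){\downarrow}$ can be computed in time $F_{s+C}(|G|)$.

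Since $s\le|G|$, **inclusion and equivalence are ACKERMANN-complete**, both for all schemes and for every fixed order $k\ge6$. The conjecture of [8] fails already over six letters. Over $s$ letters, the level in the fast-growing hierarchy is $s\pm O(1)$. Theorem B also gives the first upper bound for higher-order pushdown automata of order at least 3.

Asada and Kobayashi conjectured that Kruskal's tree theorem extends to simply typed λ-terms, and they also stated a weaker periodicity conjecture. They proved both up to order 2 [2] and a variant at order 3 [3]. Section 6 gives the precise statements.

**Theorem C.** Both conjectures of Asada and Kobayashi are false, at a type of order 5.

### Method and credit

We build on two ideas of Zetzsche [15], whose paper does not treat general recursion schemes.

The first is the *ideal witness*: whether an ideal is contained in $L{\downarrow}$ can be tested on one sufficiently pumped word. In [15], the pumping exponent comes from a bound on the ideal length of $L{\downarrow}$. We reverse this dependence. We bound the exponent directly, and then use failed witnesses to construct the ideals. To bound the exponent, we prove a quantitative form of the narrowing and order reduction of [5] (see also [1, 6]).

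The second is that the ability to generate very long words of bounded length makes downward closures hard to compare. We obtain such words after a fixed prefix, which certifies that a computation was carried out correctly. The certificate uses pools of names that are repeatedly rebuilt and finally audited. This device appears in Uezato's recent construction of non-context-sensitive higher-order languages [13], where the complexities are elementary. What we add is that audits remain sound under taking subwords, and that they can be nested, with each certified counter value determining the number of names in the next loop.

## 2. Conventions

Types are built from $o$ by $\to$, with $\mathrm{ord}(o)=0$ and $\mathrm{ord}(\sigma\to\tau)=\max(\mathrm{ord}(\sigma)+1,\mathrm{ord}(\tau))$. Terms of type $o$ are *ground*.

A *scheme* $G$ over a nonempty alphabet $\Sigma$ has finitely many typed nonterminals, a start nonterminal $H_0:o$, and finitely many rules $H\,x_1\cdots x_n\to t$. Both sides are ground. The term $t$ is built by application from the parameters, the nonterminals, letters $c:o\to o$, and an end marker $\mathsf e:o$. A nonterminal may have any number of rules.

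The language $L(G)$ consists of the words $c_1\cdots c_m$ such that outermost rewriting takes $H_0$ to $c_1(\cdots(c_m\,\mathsf e))$. The order of $G$ is the largest order of a nonterminal. The size $|G|\ge2$ includes the types and the alphabet.

In right-hand sides we also allow λ-abstraction, choice $t+t'$ between ground terms, and a nonterminal $\Omega:o$ without rules. Lambda lifting removes abstractions and choices at polynomial cost. If all variables and abstractions have order at most 5, the new nonterminals have order at most 6.

We use the standard least-fixed-point semantics. The type $o$ denotes $\mathcal P(\Sigma^*)$, and function types denote continuous maps. The marker $\mathsf e$ denotes $\{\varepsilon\}$, a letter $c$ denotes $Z\mapsto cZ$, and $+$ denotes union. A closed ground term then denotes its language. The usual argument for this is recalled in the proof of Lemma 5.

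The value $F_d(x)$ is monotone in $d$ and $x$. Every primitive recursive function is bounded on $x\ge1$ by some $F_d$.

## 3. The lower bound

### 3.1 Counting with pools

Let $X,Y$ be sets of *names*. Write $(X,Y)\to_n(X',Y')$, and call this a *round*, if $(X',Y')$ can be obtained as follows.

1. Start with $X'=\emptyset$ and $Y'=\{v\}$ for some $v\in X$.
2. Exactly $n$ times, either put an element of $X$ into $X'$ or put an element of $Y$ into $Y'$.

A name may be chosen repeatedly.

**Lemma 1.** Consider sequences $(X_0,Y_0)\to_n\cdots\to_n(X_t,Y_t)$ with $Y_0=\emptyset$.

(a) If $|Y_t|\ge n+1$, then $t=n+1$.

(b) Every $(n+1)$-element subset $Z$ of $X_0$ equals $Y_{n+1}$ for some such sequence.

*Proof.* (a) The sets $X_j\cup Y_j$ decrease with $j$, and $|X_j|+|Y_j|\le n+1$ for $j\ge1$. Hence $|Y_t|=n+1$, and for $1\le j\le t$ the set $Y_t$ is the disjoint union of $X_j$ and $Y_j$.

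For $1\le j<t$, the inclusion $X_{j+1}\subseteq X_j$ therefore gives $Y_{j+1}\supseteq Y_j$. By the definition of a round, there is $v\in X_j$ with $v\in Y_{j+1}\subseteq Y_j\cup\{v\}$. So $|Y_{j+1}|=|Y_j|+1$. Since $|Y_1|=1$, we get $t=n+1$.

(b) In the first round, put one element of $Z$ into $Y_1$ and the others into $X_1$. In each later round, move one name from the first set to the second and copy the other $n$. ∎

### 3.2 A program with a certifying output

We define nondeterministic programs $P_i$. They act on a global counter $x$ and print letters from $a,b,\#_1,\#_2,\dots$

The program $P_0$ increments $x$ and prints $\#_1$. For $i\ge1$, the program $P_i$ has local variables $n,X,Y$ and does the following.

1. Set $n:=x$ and $(X,Y):=(\{a,b\}^n,\emptyset)$.
2. Repeat any number of times: replace $(X,Y)$ by a $\to_n$-successor, run $P_{i-1}$, and print $\#_i$.
3. Print $\#_{i+1}$, and then print a word from $Y^{n+1}$. We call this word the *audit*.

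An execution that faces an impossible choice is discarded. Every output of $P_i$ contains $\#_{i+1}$ exactly once and no $\#_j$ with $j>i+1$.

Define $u_0(n)=\#_1$. For $i\ge1$, define
$$u_i(n)=u_{i-1}(n_0)\,\#_i\cdots u_{i-1}(n_n)\,\#_i\;\#_{i+1}\;\tau_0\cdots\tau_n,$$
where $n_j=F_{i-1}^j(n)$ and $\tau_j=a^jb^{n-j}$.

**Lemma 2.** Started with $x=n$, the program $P_i$ can print $u_i(n)$. Every execution from $x=n$ whose output $w$ satisfies $u_i(n)\preceq w$ has $w=u_i(n)$ and ends with $x=F_i(n)$.

*Proof.* We use induction on $i$. The case $i=0$ is clear. For $i\ge1$, the first claim follows from Lemma 1(b) with $Z=\{\tau_0,\dots,\tau_n\}$ and the induction hypothesis.

Now let $w=w_1\#_i\cdots w_t\#_i\#_{i+1}\gamma$ be the output of an execution with $t$ iterations, and suppose $u_i(n)\preceq w$. Both words contain $\#_{i+1}$ exactly once, so $\tau_0\cdots\tau_n\preceq\gamma$. Each side consists of $n+1$ names of length $n$, so the two sides are equal. Thus the final set $Y$ contains all the $\tau_j$, and Lemma 1(a) gives $t=n+1$.

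It follows that both words contain $\#_i$ exactly $2(n+1)$ times. The embedding must match these occurrences in order, so $u_{i-1}(n_j)\preceq w_{j+1}$ for $0\le j\le n$.

The first call of $P_{i-1}$ starts with $x=n_0$. By induction it prints $u_{i-1}(n_0)$ and ends with $x=n_1$. The same argument then applies to each later call in turn. Hence $w=u_i(n)$, and the final counter value is $F_{i-1}^{n+1}(n)=F_i(n)$. ∎

### 3.3 Implementation at order 6

We use the types
$$\mathsf{Name}=o\to o,\qquad \mathsf{Pool}=(\mathsf{Name}\to o)\to o,\qquad \mathsf{Cont}=\mathsf{Pool}\to\mathsf{Pool}\to o,$$
of orders 1, 3 and 4. A word $w$ is represented by the name $\hat w:Z\mapsto wZ$. A finite set $X$ of words is represented by the pool $[X]:\kappa\mapsto\bigcup_{w\in X}\kappa(\hat w)$. Put
$$\mathsf{nil}=\lambda\kappa.\,\Omega,\qquad \mathsf{add}(v,A)=\lambda\kappa.\ \kappa\,v+A\,\kappa .$$
Then $\mathsf{nil}=[\emptyset]$ and $\mathsf{add}(\hat w,[X])=[X\cup\{w\}]$.

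The counter value $n$ is represented by two objects: a pool $T_n$, and an operator $R_n:\mathsf{Pool}\to\mathsf{Pool}\to\mathsf{Cont}\to o$ of order 5. They are given by $T_{n+1}=T_n^+$ and $R_{n+1}=R_n^+$, where
$$\begin{aligned}
T_0&=\mathsf{add}(\lambda y.y,\mathsf{nil}),\\
T^+&=\lambda\kappa.\ T\big(\lambda v.\ \kappa(\lambda y.\,a(v\,y))+\kappa(\lambda y.\,b(v\,y))\big),\\
R_0&=\lambda A\,B\,k.\ A\big(\lambda v.\ k\ \mathsf{nil}\ \mathsf{add}(v,\mathsf{nil})\big),\\
R^+&=\lambda A\,B\,k.\ R\,A\,B\,\big(\lambda A'B'.\ A(\lambda v.\,k\ \mathsf{add}(v,A')\ B')+B(\lambda v.\,k\ A'\ \mathsf{add}(v,B'))\big).
\end{aligned}$$
The term $R_0$ performs step 1 of a round, and each application of $^+$ adds one selection in step 2. So induction on $n$ gives $T_n=[\{a,b\}^n]$ and
$$R_n\,[X]\,[Y]\,k=\bigcup\{\,k\,[X']\,[Y'] : (X,Y)\to_n(X',Y')\,\}.\tag{1}$$

For the audit, let $B^!=\lambda\kappa.\,B(\lambda v.\,v(\kappa\,v))$. This pool prints each name as it is selected. Put
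$$\mathsf{audit}(R,B,y)=R\,B^!\,B^!\,(\lambda A'B'.\,y).$$
Since $[Y]^!(\lambda v.Z)=YZ$, induction on $n$ gives
$$\mathsf{audit}(R_n,[Y],Z)=Y^{n+1}Z.\tag{2}$$

At the end we will print a word of length $x$ from a given linear context-free language $E\subseteq\{a,b\}^*$. Take a grammar for $E$ with start symbol $D_0$ and rules of the forms $D\to cD'$, $D\to D'c$ and $D\to\varepsilon$. For each of its nonterminals $D$ we keep a register $V_D:o\to o$. Its initial value is $\lambda y.y$ if $D\to\varepsilon$ is a rule, and $\lambda y.\Omega$ otherwise. An increment of the counter replaces it by
$$V_D^+=\lambda y.\ \sum_{D\to cD'}c\,(V_{D'}\,y)+\sum_{D\to D'c}V_{D'}(c\,y),$$
where an empty sum is $\Omega$. After $m$ increments, $V_D$ denotes $Z\mapsto(L(D)\cap\{a,b\}^m)Z$.

We now define a scheme $G(d,n,E)$ over the letters $a,b,\#_1,\dots,\#_{d+1}$. Let $\bar z$ be the parameter list consisting of $T$, $R$, all the $V_D$, and $Q_i,A_i,B_i$ for $1\le i\le d$. The last three hold the local variables of $P_i$, in the form $R_n,[X],[Y]$.

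Let $\bar z^+$ be $\bar z$ with $T,R,V_D$ replaced by $T^+,R^+,V_D^+$. Let $\bar z_0$ consist of $T_0$, $R_0$, the initial values of the $V_D$, and $Q_i=R_0$, $A_i=B_i=\mathsf{nil}$. For $0\le j<n$ and $1\le i\le d$, the rules are
$$\begin{aligned}
H_0&\to \mathit{Up}_0\,\bar z_0,\\
\mathit{Up}_j\,\bar z&\to\mathit{Up}_{j+1}\,\bar z^+,\\
\mathit{Up}_n\,\bar z&\to\mathit{In}_d\,\bar z,\\
\mathit{In}_0\,\bar z&\to\#_1(\mathit{Out}_0\,\bar z^+),\\
\mathit{In}_i\,\bar z&\to\mathit{Loop}_i\,\bar z[Q_i:=R,\ A_i:=T,\ B_i:=\mathsf{nil}],\\
\mathit{Loop}_i\,\bar z&\to Q_i\,A_i\,B_i\,\big(\lambda A\,B.\ \mathit{In}_{i-1}\,\bar z[A_i:=A,\ B_i:=B]\big),\\
\mathit{Out}_{i-1}\,\bar z&\to\#_i(\mathit{Loop}_i\,\bar z),\\
\mathit{Loop}_i\,\bar z&\to\#_{i+1}\big(\mathsf{audit}(Q_i,B_i,\mathit{Out}_i\,\bar z)\big),\\
\mathit{Out}_d\,\bar z&\to\#_1(V_{D_0}\,\mathsf e).
\end{aligned}$$
All variables and abstractions have order at most 5, so the scheme has order 6. It can be constructed in time polynomial in $d$, $n$ and the size of the grammar for $E$.

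The program $P_{i-1}$ is called from only one place, so no call stack is needed. By (1) and (2), on register values of the intended form, the rules are exactly the right-linear equations of the program's configuration graph. Their least solution shows that $L(G(d,n,E))$ consists of the words $w\,\#_1\,y$ such that

- some execution of $P_d$ from $x=n$ prints $w$ and ends with a value $x=m$, and
- $y\in E\cap\{a,b\}^m$.

**Proposition 3.** Let $d\ge1$, $N=F_d(n)$, and $y\in\{a,b\}^*$ with $|y|\ge N$. Then
$$u_d(n)\,\#_1\,y\in L(G(d,n,E)){\downarrow}\iff |y|=N\text{ and }y\in E.$$

*Proof.* Lemma 2 gives the implication from right to left. Conversely, suppose $u_d(n)\#_1y\preceq w\#_1y'$, where the latter word is generated as above. Both words contain exactly one $\#_{d+1}$, and exactly one $\#_1$ after it. Hence $u_d(n)\preceq w$ and $y\preceq y'$. By Lemma 2, $|y'|=N$. So $y=y'\in E$. ∎

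### 3.4 Proof of Theorem A

**Size.** Take $E=\{a,b\}^*$. An NFA for the downward closure accepts $u_d(n)\#_1a^N$. If it has at most $N$ states, it repeats a state while reading $a^N$. It then accepts $u_d(n)\#_1a^{N'}$ for some $N'>N$, which contradicts Proposition 3.

**Hardness.** Let $d\ge3$, and take a problem decidable in time $F_d(p(|\alpha|))$ on input $\alpha$. Fix a deterministic one-tape machine that decides it with polynomial overhead.

Encode computations as sequences of configurations over an alphabet $\Delta$, with every second configuration reversed. Let $U\subseteq\Delta^*$ be the set of accepting computations on $\alpha$. It has at most one element. The complement $\Delta^*\setminus U$ has a linear grammar of polynomial size (cf. [4]). Indeed, errors in the format or in the first or last configuration are regular conditions. A one-turn pushdown automaton detects a wrong step by pushing one configuration and popping it against the next.

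Choose a binary block code $g$ for $\Delta\cup\{\dashv\}$, where $\dashv$ is a new symbol, and put
$$E=\{a,b\}^*\setminus\big(g(U{\dashv})\,\{a,b\}^*\big).$$
This language is linear. It is the union of $g((\Delta^*\setminus U){\dashv})\{a,b\}^*$ and the regular complement of $g(\Delta^*{\dashv})\{a,b\}^*$.

An accepting computation, if there is one, has a code of length polynomial in $F_d(p(|\alpha|))+|\alpha|$. For $d\ge3$ we have $F_d(m+1)\ge F_2(F_d(m))\ge2^{F_d(m)}$. So for a suitable $n=p(|\alpha|)+|\alpha|+O(1)$, the code has length at most $N=F_d(n)$.

Let $G_1=G(d,n,\{a,b\}^*)$ and $G_2=G(d,n,E)$.

- If the machine rejects, then $E=\{a,b\}^*$, and so $L(G_1)=L(G_2)$.
- If it accepts, then some word $y$ of length $N$ lies outside $E$. By Proposition 3, $u_d(n)\#_1y$ belongs to $L(G_1){\downarrow}$ but not to $L(G_2){\downarrow}$.

Thus inclusion and equivalence both hold exactly when the machine rejects. Since $\mathbf F_d$ is closed under complement, both problems are $\mathbf F_d$-hard. For a time bound $F_\omega(p(|\alpha|))$, the same reduction with $d=p(|\alpha|)+3$ gives ACKERMANN-hardness. ∎

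## 4. Ideal witnesses for schemes

An *atom* is a language $\{c,\varepsilon\}$ with $c\in\Sigma$, or $\Gamma^*$ with $\emptyset\ne\Gamma\subseteq\Sigma$. An *ideal expression* of length $\ell\ge0$ is a product $I=J_1\cdots J_\ell$ of atoms.

Let $w_\Gamma$ list each letter of $\Gamma$ once. Following [15], define the *witnesses*
$$w_m(\{c,\varepsilon\})=c,\qquad w_m(\Gamma^*)=w_\Gamma^m,\qquad w_m(I)=w_m(J_1)\cdots w_m(J_\ell).$$

**Theorem 4.** There is a monotone primitive recursive function $f\ge1$ with the following property. For every scheme $G$, every ideal expression $I$ of length $\ell$, and $m=f(|G|+\ell)$,
$$w_m(I)\in L(G){\downarrow}\ \Longrightarrow\ I\subseteq L(G){\downarrow}.$$
Moreover, given $G$ and $w$, one can decide $w\in L(G){\downarrow}$ in primitive recursive time.

All constructions in this section use only products, powersets and function spaces of finite sets, nested along types, together with boundedly many iterations. They are therefore primitive recursive, uniformly in the order.

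### 4.1 Counting grammars

A *counting grammar* of dimension $r\ge1$ has typed nonterminals, a ground start nonterminal, and no terminals. Its rules have the form
$$H\,\bar x\to(v;\ t_1,\dots,t_p),\qquad v\in\mathbb N^r,\quad p\ge0,$$
where $H\bar x$ and the $t_i$ are ground applicative terms.

A *run* of a closed ground term $H\bar u$ is a finite tree. Its root carries a rule for $H$, and its $p$ immediate subtrees are runs of the terms $t_i[\bar u/\bar x]$. Its *weight* is the sum of the vectors at all its nodes. Runs of the grammar are runs of its start nonterminal. "Weight at least $m$" means at least $m$ in every coordinate.

The grammar is *unbounded* if it has runs of weight at least $m$ for every $m$. A number $m$ is a *threshold* if the existence of one run of weight at least $m$ implies that the grammar is unbounded.

Let $K\ge2$ bound $p+\max_i v_i$ over all rules. Given a run and a coordinate $i$, form a *heavy branch* by starting at the root and always moving to a child whose subtree has the largest $i$-weight. Call a node of this branch *gaining* if its own vector, or the subtree of one of its children off the branch, has positive $i$-weight. If there are $g_i$ gaining nodes, then
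$$\text{the $i$-weight of the run is at most }K^{g_i}.\tag{3}$$
This follows by induction up the branch. A non-gaining node adds nothing. A gaining node turns a bound $K^g$ into at most $v_i+pK^g\le K^{g+1}$.

### 4.2 Pruning

**Lemma 5.** From a counting grammar $G$ one can construct a counting grammar $G^\circ$ of the same order such that:

(a) for every run of $G^\circ$, some run of $G$ has at least the same weight in each coordinate;

(b) if $G$ has a run of weight at least $K^m$, then $G^\circ$ has a run of weight at least $m$ with at most $r$ leaves.

One can also decide whether $G$ has a run.

*Proof.* Let $\mathrm{supp}(v)\in\{0,1\}^r$ indicate the positive coordinates of $v$. Put $\mathcal D_o=\mathcal P(\{0,1\}^r)$, ordered by inclusion. Let $\mathcal D_{\sigma\to\tau}$ consist of the monotone maps $\mathcal D_\sigma\to\mathcal D_\tau$. By iteration in these finite lattices, compute the least solution of
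$$[\![H]\!]\,\bar d=\{\mathrm{supp}(v+b_1+\dots+b_p) : H\bar x\to(v;t_1,\dots,t_p)\text{ is a rule},\ b_i\in[\![t_i]\!]_{\bar x\mapsto\bar d}\}.$$

For closed ground $t$, the set $[\![t]\!]$ is exactly the set of supports of weights of runs of $t$. It contains these supports by induction on runs. For the converse, define a relation $d\lhd t$ between values and closed terms:

- At type $o$, it means that every element of $d$ is the support of the weight of a run of $t$.
- At function types, it means that $d(d')\lhd t\,t'$ whenever $d'\lhd t'$.

By induction, every approximant of $[\![H]\!]$ is related to $H$. Hence $[\![t]\!]\lhd t$, as required. In particular, $G$ has a run exactly when its start nonterminal has a nonempty value.

Next we make these values available to the rules, by the standard annotation with a finite model (cf. [11]). An *index* of the type $\sigma_1\to\dots\to\sigma_n\to o$ is a tuple in $\prod_j\mathcal D_{\sigma_j}$. Replace each nonterminal or variable $h$ by copies $h_{\bar d}$, one for each index of its type. In place of an argument of type $\sigma_j$, a copy takes one argument for each index of $\sigma_j$. This preserves orders.

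Given values $\eta$ for the variables, translate terms by
$$h^{\bar d}=h_{\bar d},\qquad (t\,u)^{\bar d}=t^{([\![u]\!]_\eta,\bar d)}\ (u^{\bar e})_{\bar e},$$
where $\bar e$ ranges over the indices of the type of $u$. Each rule for $H$ gives a rule for $H_{\bar d}$, by translating its right-hand side under $\eta=(\bar x\mapsto\bar d)$.

The translation commutes with substituting closed terms whose values are $\bar d$. So the new grammar has the same runs as $G$. Moreover, at every node of a run, $[\![t_i]\!]_\eta$ is the value of the closed term at the $i$-th child.

To obtain $G^\circ$, add all variants of these rules in which some children $t_i$ are deleted and, for each deleted child, an element of $[\![t_i]\!]_\eta$ is added to $v$.

For (a), reattach to each deleted child a run with the chosen support.

For (b), keep the union of $r$ heavy branches, one for each coordinate. Delete every subtree hanging off this union and record its support. The result has at most $r$ leaves, and the support of every retained subtree is unchanged. Each gaining node of the $i$-th branch therefore still contributes at least 1 to coordinate $i$, through its own vector or through a subtree off that branch. These contributions are disjoint, and $g_i\ge m$ by (3). ∎

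### 4.3 Lowering the order

**Lemma 6.** From a counting grammar $G$ of order $k\ge1$ one can construct a counting grammar $G^\dagger$ of order at most $k-1$ such that:

(a) the weight of every run of $G^\dagger$ is the weight of a run of $G$;

(b) the weight of every run of $G$ with at most $r$ leaves is the weight of a run of $G^\dagger$.

*Proof.* We label the leaves by distinct elements of $\{1,\dots,r\}$ and record which arguments produce which labels. After this refinement, every ground argument is used exactly once. It can then be started immediately instead of being passed as an argument.

**Profiles.** We define *profiles* and their *charges* by induction on types. A profile of $\sigma_1\to\dots\to\sigma_n\to o$ is a tuple $\theta=(\Theta_1,\dots,\Theta_n;S)$ such that:

- $\emptyset\ne S\subseteq\{1,\dots,r\}$;
- each $\Theta_j$ is a set of profiles of $\sigma_j$ with nonempty charge;
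- the charges $\mathrm{ch}(\xi)$, taken over all pairs $(j,\xi)$ with $\xi\in\Theta_j$, are pairwise disjoint subsets of $S$.

The charge $\mathrm{ch}(\theta)$ is $S$ minus the union of these subsets. A profile is *linear* if its charge is nonempty, and *neutral* otherwise. A profile of $o$ is just a set $S$, and is linear. Let $\bar\Theta_j$ be $\Theta_j$ together with all neutral profiles of $\sigma_j$.

**Refined terms.** Introduce a symbol $h_\theta$, of charge $\mathrm{ch}(\theta)$, for each nonterminal or variable $h$ and each profile $\theta$ of its type. Define refinement inductively:

- $h_\theta$ refines $h$ at $\theta$.
- Suppose $t'$ refines $t$ at $(\Theta_1,\dots,\Theta_n;S)$, and $u_\xi$ refines $u$ at $\xi$ for each $\xi\in\bar\Theta_1$. Then $t'\,(u_\xi)_{\xi\in\bar\Theta_1}$ refines $t\,u$ at $(\Theta_2,\dots,\Theta_n;S)$.

The last expression is one application to a family of arguments, which may be empty. A refined term is *ground* if its profile is a profile of $o$. Induction on terms gives two facts.

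(i) In a refinement at $\theta$, the charges of all symbol occurrences are pairwise disjoint and have union $\mathrm{ch}(\theta)$. In particular, a refinement at a neutral profile has no ground subterm.

(ii) Every term has exactly one refinement at each neutral profile of its type. Indeed, in the application case neutrality forces $\Theta_1=\emptyset$, and then all profiles involved are neutral.

**Refined rules.** Take a rule $H\bar x\to(v;t_1,\dots,t_p)$ and a profile $\theta=(\Theta_1,\dots,\Theta_n;S)$ of the type of $H$. Form all rules
$$H_\theta\,(x_{1,\xi})_{\xi\in\bar\Theta_1}\cdots(x_{n,\xi})_{\xi\in\bar\Theta_n}\to(v;t_1',\dots,t_p')$$
that satisfy these two conditions:

- each $t_i'$ refines $t_i$ at a set $S_i$, and the $S_i$ are pairwise disjoint subsets of $S$;
- the linear variables occurring on the right are exactly the $x_{j,\xi}$ with $\xi\in\Theta_j$.

By (i), each of these linear variables occurs exactly once. The start symbol is the old one with profile $\{1,\dots,r\}$.

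Refinement is preserved by substitution. So every refined run projects to a run of $G$ of the same weight.

Conversely, we claim that if a closed ground term $t=H\bar u$ has a run with at most $|S|$ leaves, then some refinement of $t$ at $S$ has a run of the same weight. We use induction on the run. Let $H\bar x\to(v;t_1,\dots,t_p)$ be its first rule. Choose disjoint sets $S_i\subseteq S$ whose sizes are the numbers of leaves of the $p$ subruns. By induction, there are refinements $t_i''$ of $t_i[\bar u/\bar x]$ at $S_i$ with runs of the required weights.

By induction on the structure of $t_i$, the term $t_i''$ arises from a refinement $t_i'$ of $t_i$ at $S_i$ by replacing each occurrence of a variable $x_{j,\xi}$ with some refinement of $u_j$ at $\xi$. By (i), a linear variable occurs at most once in all of $t_1',\dots,t_p'$. By (ii), there is only one possible replacement for a neutral variable. The replacements thus form a single substitution $x_{j,\xi}\mapsto u_{j,\xi}$, which (ii) extends to all neutral $\xi$.

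Let $\Theta_j$ be the set of linear $\xi$ for which $x_{j,\xi}$ occurs. By (i), $\theta=(\Theta_1,\dots,\Theta_n;S)$ is a profile. The term $H_\theta(u_{1,\xi})_\xi\cdots(u_{n,\xi})_\xi$ refines $t$ at $S$ and rewrites to $(v;t_1'',\dots,t_p'')$. This proves the claim.

It remains to construct a grammar of lower order with the same run weights as the refined grammar.

**Removing ground arguments.** For a refined term $t$, obtain $t^\dagger$ by deleting all families of ground arguments and listing each remaining family in a fixed order. A symbol with profile $\theta$ now has the type $\theta^\dagger$ whose arguments are the types $\xi^\dagger$ for $\xi\in\bar\Theta_j$ and $\sigma_j\ne o$. By induction on types, if $\theta$ is a profile of $\sigma$, then $\mathrm{ord}(\theta^\dagger)\le\max(\mathrm{ord}(\sigma)-1,0)$.

Let $\mathrm{Gr}(t)$ be the multiset of the terms $s^\dagger$, where $s$ ranges over all occurrences of non-variable ground subterms of $t$. This includes $t$ itself if it qualifies. Extend $\mathrm{Gr}$ additively to multisets of terms. For each refined rule $l\to(v;t_1',\dots,t_p')$, give $G^\dagger$ the rule
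$$l^\dagger\to\big(v;\ \mathrm{Gr}(t_1')+\dots+\mathrm{Gr}(t_p')\big).$$

Consider a closed instance $t=l\rho$, where $\rho$ is a substitution. Let $M$ be the sum of $\mathrm{Gr}(x\rho)$ over the linear parameters $x$ of $l$. Neutral arguments have no ground subterms, and each linear parameter occurs exactly once on the right. Therefore
$$\mathrm{Gr}(t)=\{t^\dagger\}+M,\qquad \sum_i\mathrm{Gr}(t_i'\rho)=\sum_i\mathrm{Gr}(t_i')\rho^\dagger+M,\tag{4}$$
where $\rho^\dagger$ maps each non-ground parameter $x$ to $(x\rho)^\dagger$. In words, applying the refined rule to $t$ changes $\mathrm{Gr}$ exactly as applying the corresponding rule of $G^\dagger$ to the member $t^\dagger$.

View a run as a sequence of rewriting steps on a multiset of closed ground terms, ending in the empty multiset. By (4), every refined run gives a run of $G^\dagger$ of the same weight.

Conversely, let $\mathcal M$ be a multiset of closed ground refined terms, and suppose we are given a $G^\dagger$-run for every member of $\mathrm{Gr}(\mathcal M)$. If $\mathcal M$ is nonempty, pick $t\in\mathcal M$. Apply to it a refined rule underlying the first rule of the run of $t^\dagger$. By (4), we again have runs for all members of the new multiset $\mathrm{Gr}$, and their total size has dropped by one. By induction, $\mathcal M$ has refined runs of the same total weight. Applying this to the start symbol completes the proof. ∎

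### 4.4 Thresholds and witnesses

**Proposition 7.** A threshold $\mathrm{thr}(G)$ for a counting grammar $G$ can be computed primitive recursively.

*Proof.* Suppose $G$ has order 0 and $q$ nonterminals. Put $\mathrm{thr}(G)=K^{q+1}$. In a run of weight at least $K^{q+1}$, the heavy branch for each coordinate $i$ has at least $q+1$ gaining nodes, by (3). Two of them carry the same nonterminal, and the context between them has positive $i$-weight. For each $i$, insert $m$ copies of this context above its upper node. The result is a run of weight at least $m$, so $G$ is unbounded.

For positive order, put $\mathrm{thr}(G)=K^{\mathrm{thr}(G')}$, where $G'=(G^\circ)^\dagger$. If $G$ has a run of weight at least $\mathrm{thr}(G)$, then parts (b) of Lemmas 5 and 6 give a run of $G'$ of weight at least $\mathrm{thr}(G')$. So $G'$ is unbounded. By parts (a), so is $G$.

The recursion has depth at most the order of $G$, so the computation is primitive recursive. ∎

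*Proof of Theorem 4.* Let $\mathcal A$ be an NFA with state set $Q$ and initial state $q_0$, whose transitions carry weights in $\mathbb N^r$. We form its product with $G$. Replace each symbol $h$ by copies $h_q$ for $q\in Q$, and translate terms by $h^q=h_q$ and $(t\,u)^q=t^q(u^{q'})_{q'\in Q}$. Treat the copies of terminals as nonterminals. The rules are:

- $H_q\,(x_{j,q'})_{j,q'}\to(0;t^q)$ for each rule $H\bar x\to t$ of $G$;
- $c_q\,(y_{q'})_{q'}\to(v;y_{q''})$ for each transition from $q$ to $q''$ with letter $c$ and weight $v$;
- $\mathsf e_q\to(0;\ )$ for each final state $q$.

The translation commutes with substitution. Hence the weights of runs from $(H_0)_{q_0}$ are exactly the weights of accepting runs of $\mathcal A$ on words of $L(G)$.

To decide $w\in L(G){\downarrow}$, let $\mathcal A$ accept the superwords of $w$, with zero weights. Then use Lemma 5 to test whether the product has a run.

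Now let $I$ have $r$ starred atoms. If $r=0$, then $I=\{w_m(I)\}{\downarrow}$ and the implication is trivial.

Otherwise, let $\mathcal A$ guess a subword $z_1\cdots z_\ell$ of its input, where $z_j=c$ if $J_j=\{c,\varepsilon\}$, and $z_j\in w_\Gamma^*$ if $J_j=\Gamma^*$. It counts the copies of $w_\Gamma$ in a separate coordinate for each starred atom. The product has a run of weight at least $m$ if and only if $w_m(I)\in L(G){\downarrow}$.

By Proposition 7, the threshold of the product is at most $f(|G|+\ell)$ for a monotone primitive recursive $f\ge1$. If $w_m(I)\in L(G){\downarrow}$ for $m=f(|G|+\ell)$, then the product is unbounded, so $w_{m'}(I)\in L(G){\downarrow}$ for all $m'$. Every word of $I$ is a subword of one of these. ∎

## 5. Proof of Theorem B

Let $L=L(G)$ and $s=|\Sigma|$. We build a tree of ideal expressions with root $\Sigma^*$. The analysis by descending ideals is in the spirit of Lazić and Schmitz [7].

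### The algorithm

At a node $I=J_1\cdots J_\ell$, put $m=f(|G|+\ell)$ and test whether $w_m(I)\in L{\downarrow}$.

If so, $I$ is an *accepted* leaf. By Theorem 4, $I\subseteq L{\downarrow}$.

If not, $I$ has $\ell$ children. The $j$-th child replaces $J_j$ by an expression $J_j^-$:

- If $J_j=\{c,\varepsilon\}$, then $J_j^-$ is the empty product.
- If $J_j=\Gamma^*$ and $w_\Gamma^m=c_1\cdots c_p$, then
$$J_j^-=(\Gamma\setminus\{c_1\})^*\,\{c_1,\varepsilon\}\,(\Gamma\setminus\{c_2\})^*\cdots\{c_{p-1},\varepsilon\}\,(\Gamma\setminus\{c_p\})^*,$$
with factors $\emptyset^*$ omitted.

Every word of $J_j$ that does not contain $w_m(J_j)$ as a subword lies in $J_j^-$. For a starred atom, this follows by matching $c_1,c_2,\dots$ greedily from the left.

Suppose $I$ is not accepted, and let $z=z_1\cdots z_\ell\in L{\downarrow}$ with $z_j\in J_j$. Since $L{\downarrow}$ is downward closed, $w_m(I)\not\preceq z$. So $w_m(J_j)\not\preceq z_j$ for some $j$, and $z$ lies in the $j$-th child.

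Thus, if the tree is finite, $L{\downarrow}$ is the union of its accepted leaves.

### The size of the tree

Give $\Gamma^*$ degree $|\Gamma|$, and give $\{c,\varepsilon\}$ degree 0. The *rank* of an expression is the vector in $\mathbb N^{s+1}$ that counts its atoms of degrees $s,s-1,\dots,0$. Passing to a child replaces one atom by atoms of smaller degree. So the rank decreases strictly in the lexicographic order.

Call $x=|G|+\ell$ the *norm* of an expression of length $\ell$. Its children have norm at most $x+2xf(x)$. Choose an absolute constant $C_0$ such that this is at most $F_{C_0}(x)$ for all $x\ge1$. We need the following standard estimate.

**Lemma 8.** Let $v_0>\dots>v_{t-1}$ be lexicographically decreasing in $\mathbb N^j$, with all entries of $v_i$ at most $F_k^i(x)$. Then $F_k^t(x)\le F_{k+j}(x)$.

*Proof.* For $j=0$ we have $t\le1$. For $j\ge1$, split the sequence into at most $x+1$ blocks with constant first coordinate. If a block starts at position $i$ and has length $t'$, induction gives $F_k^{i+t'}(x)\le F_{k+j-1}(F_k^i(x))$. Combining the blocks gives $F_k^t(x)\le F_{k+j-1}^{x+1}(x)=F_{k+j}(x)$. ∎

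Apply the lemma to the ranks along a branch, with $k=C_0$, $j=s+1$ and $x=|G|+1$. It shows that the depth of the tree and the norms of all its nodes are at most
$$B=F_{C_0+s+1}(|G|+1).$$
The tree therefore has at most $(B+1)^B$ nodes.

By Theorem 4, the work at each node is bounded by a fixed primitive recursive function of $B$. So is the work of building and determinizing an NFA for the union of the accepted leaves. For a suitable absolute constant $C_1$, the total time is at most
$$F_{s+C_1}^3(|G|)\le F_{s+C_1+1}(|G|).$$
This proves Theorem B. ∎

## 6. Proof of Theorem C

In this section, terms are closed simply typed λ-terms over ranked tree constructors, modulo βη. They contain neither recursion nor choice. Asada and Kobayashi [2] consider families $(\preceq_\sigma)_\sigma$ of quasi-orders, one on the terms of each type $\sigma$, such that:

- **(K1)** $t\preceq_o t'$ if and only if the normal form of $t$ embeds homeomorphically in that of $t'$;
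- **(K2)** $t\preceq_{\sigma\to\tau}t'$ and $u\preceq_\sigma u'$ imply $t\,u\preceq_\tau t'u'$.

Their *Kruskal conjecture* says that some such family consists of well-quasi-orders. Their *periodicity conjecture* says that for some such family, all $t:\sigma\to\sigma$ and $u:\sigma$ admit $i,j>0$ with
$$t^iu\preceq_\sigma t^{i+j}u\preceq_\sigma t^{i+2j}u\preceq_\sigma\cdots.$$

Take binary constructors $\mathsf{br},\mathsf g$, unary constructors $a,b$, and a leaf $\mathsf e$. Redefine $\mathsf{Name}=o$, so that $\mathsf{Pool}$ and $\mathsf{Cont}$ have orders 2 and 3. Consider the Church numerals $\underline t=\lambda h\,k.\,h^t k$ at the order-5 type $(\mathsf{Cont}\to\mathsf{Cont})\to\mathsf{Cont}\to\mathsf{Cont}$.

**Proposition 9.** In every family satisfying (K1) and (K2), the numerals $\underline1,\underline2,\underline3,\dots$ are pairwise incomparable.

This refutes the Kruskal conjecture. Taking $t$ to be the successor and $u=\underline0$ refutes the periodicity conjecture.

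*Proof.* Suppose $\underline i\preceq\underline j$ with $i,j\ge1$, and put $n=i-1$. Define $\mathsf{nil}$, $\mathsf{add}$ and $R_n$ as in Section 3.3, reading $+$ as $\mathsf{br}$ and $\Omega$ as $\mathsf e$.

The names are now the trees $\tau_q=a^qb^{n-q}\mathsf e$ for $0\le q\le n$. A *pool term for $X$* is a term obtained from $\mathsf{nil}$ by adding exactly the names in $X$, possibly with repetitions. Let $T$ be a pool term for $X_0=\{\tau_0,\dots,\tau_n\}$. Put
$$\begin{aligned}
\langle v_0,\dots,v_n\rangle&=\mathsf g\,v_0\,(\mathsf g\,v_1\cdots(\mathsf g\,v_n\,\mathsf e)),\\
\mathsf{step}&=\lambda k\,A\,B.\ R_n\,A\,B\,k,\\
\mathsf{out}&=\lambda A\,B.\ B(\lambda v_0.\cdots B(\lambda v_n.\ \langle v_0,\dots,v_n\rangle)),\\
M_t&=\underline t\ \mathsf{step}\ \mathsf{out}\ T\ \mathsf{nil}.
\end{aligned}$$
Reflexivity and (K2) give $M_i\preceq_o M_j$.

For a ground term $M$, let $\Lambda(M)$ be the set of outermost $\mathsf g$-rooted subtrees of its normal form. Then $\Lambda(\mathsf e)=\emptyset$ and $\Lambda(\mathsf{br}\,M\,M')=\Lambda(M)\cup\Lambda(M')$. Hence a pool term $A$ for $X$ satisfies $\Lambda(A\,\kappa)=\bigcup_{v\in X}\Lambda(\kappa\,v)$.

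The induction that proved (1) now applies again. If $A,B$ are pool terms for $X,Y$, then $\Lambda(R_n\,A\,B\,k)$ is a union of sets $\Lambda(k\,A'B')$, where the pairs $(A',B')$ are pool terms representing exactly the $\to_n$-successors of $(X,Y)$.

So $\Lambda(M_t)$ consists of the trees $\langle v_0,\dots,v_n\rangle$ with $v_0,\dots,v_n\in Y_t$, for some sequence of $t$ rounds from $(X_0,\emptyset)$. All these trees have the same size. By Lemma 1, the tree $\pi=\langle\tau_0,\dots,\tau_n\rangle$ belongs to $\Lambda(M_t)$ if and only if $t=n+1=i$.

Thus $\pi$ is a subtree of the normal form of $M_i$. By (K1), it embeds in the normal form of $M_j$. Its root is labelled $\mathsf g$, so it embeds in a member of $\Lambda(M_j)$. That member has the same size as $\pi$, and therefore equals $\pi$. Hence $j=i$. ∎

## 7. What remains open

Our lower bound uses unsafe schemes of order 6. We do not determine whether downward closures are elementary at orders 3 to 5, or for safe schemes of each fixed order. Theorem B gives an upper bound in both cases.

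The Kruskal conjecture remains open at orders 3 and 4. Theorem C refutes the hypothesis of the conditional pumping lemma in [2], but not its conclusion.
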